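\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\T{{\mathbb T}}
\def\e{\varepsilon}
\def\one{{\bf 1}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Zero dispersion asymptotics for Benjamin--Ono]{Weak and strong zero dispersion asymptotics for the Benjamin--Ono equation with general data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Benjamin--Ono equation on the line has a weak zero dispersion limit for every real initial datum in $L^2(\R)$. We compute this limit and the limit of the square of the solution, and we deduce a necessary and sufficient condition for strong convergence. For every datum in $H^1(\R)$ we also describe the oscillations: the solution differs from an explicit modulated multiphase wave by a remainder which tends to $0$ almost everywhere and in $L^2(\R)$. Such a description was known for rational data, and in $L^2$ only with at most one phase. The proofs combine G\'erard's explicit formula with a positivity property and a Wiener--Hopf factorization.
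\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the behavior, as $\e\to0^+$, of the real valued solution of
\begin{equation}\label{BO}
\partial_tu^\e+\partial_x[(u^\e)^2]=\e\,\partial_x|D|u^\e,\qquad u^\e(0,x)=u_0(x),\quad x\in\R .
\end{equation}
For fixed $\e$, this problem is globally well posed in $H^1(\R)$ \cite{T04} and in $L^2(\R)$ \cite{IK07,MP12}, and the flow preserves the $L^2$ norm. Once the characteristics $x=y+2tu_0(y)$ of the inviscid Burgers equation have crossed, $u^\e$ develops oscillations of wavelength $\e$. As in the work of Lax and Levermore \cite{LL83} on the Korteweg--de Vries equation, one first looks for the weak limit of $u^\e$. One then tries to describe the oscillations themselves.

The weak limit was identified for bell shaped data by Miller--Xu \cite{MX11} and Miller--Wetzel \cite{MW16} on the line, and by Gassot \cite{Ga23} on the circle. It is the alternating sum of the branches of the multivalued Burgers solution. Using his explicit formula \cite{G23}, G\'erard \cite{G} proved that the weak limit exists for all $u_0\in L^2\cap L^\infty$, and obtained the alternating sum for $C^1$ data such that $u_0$ and $u_0'$ vanish at infinity. Chen \cite{Ch} extended the existence result to $u_0\in L^2\cap L^\infty_{\rm loc}$ with $u_0(x)=o(|x|)$, and raised the question of general $L^2$ data. M\ae hlen \cite{Mae} treated bounded and locally semibounded data on the circle. He also pointed out the obstacle to going further: a Toeplitz operator with a real $L^2$ symbol need not be essentially selfadjoint.

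The oscillations were described by Blackstone, Gassot, G\'erard and Miller \cite{BGGM} when $u_0$ is rational with simple poles. Outside a discriminant locus, they approximate $u^\e$ within $O(\e)$ by a modulated multiphase wave of Dobrokhotov and Krichever \cite{DK91}. They deduce an approximation in $L^2(\R)$ when there is at most one phase. They leave open the case of nonrational data, which does not follow by density, and the $L^2$ approximation with several phases. We refer to \cite{GGM} for a survey, and to \cite{GH} for weak limits along the Benjamin--Ono hierarchy.

Here we answer Chen's question, and the two questions of \cite{BGGM} for all data in $H^1(\R)$.

\subsection{Statement of the results}
All initial data are real valued. For $u_0\in L^2(\R)$, let
$$\Sigma(t,x)=\{\lambda\in\R:\ \lambda<u_0(x-2t\lambda)\},$$
and define
\begin{equation}\label{ZDE}
\begin{aligned}
ZD[u_0](t,x)&=\int_\R\big(\one_{\Sigma(t,x)}-\one_{(-\infty,0)}\big)(\lambda)\,d\lambda,\\
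E[u_0](t,x)&=\int_\R2\lambda\,\big(\one_{\Sigma(t,x)}-\one_{(-\infty,0)}\big)(\lambda)\,d\lambda .
\end{aligned}
\end{equation}
The second integrand is nonnegative, and $\int E[u_0](t,x)\,dx=\|u_0\|_{L^2}^2$ by Fubini's theorem. Hence both integrals converge absolutely for almost every $x$. The first one is Brenier's transport--collapse operator \cite{B84}; the zero dispersion limit on the circle is written in this form in \cite{Mae}.

\begin{theorem}\label{weak}
Let $u_0\in L^2(\R)$ and $t\in\R$. As $\e\to0$, $u^\e(t)$ converges to $ZD[u_0](t)$ weakly in $L^2(\R)$, and
$$\int_\R\varphi(x)\,u^\e(t,x)^2\,dx\longrightarrow\int_\R\varphi(x)\,E[u_0](t,x)\,dx$$
for every bounded continuous function $\varphi$. The same conclusions hold if $u^\e(0)$ depends on $\e$ and tends to $u_0$ in $L^2(\R)$.
\end{theorem}

The second limit measures exactly the lack of compactness.

\begin{corollary}\label{criterion}
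Let $u_0\in L^2(\R)$, $t\in\R$ and $u=ZD[u_0](t)$. For every interval $I\subset\R$,
$$\lim_{\e\to0}\int_I|u^\e(t,x)-u(x)|^2\,dx=2\int_I\ \int_{\Sigma(t,x)\,\triangle\,(-\infty,u(x))}|\lambda-u(x)|\,d\lambda\,dx .$$
In particular, $u^\e(t)$ converges strongly in $L^2(\R)$ if and only if $y\mapsto y+2tu_0(y)$ is almost everywhere equal to a nondecreasing function.
\end{corollary}

We turn to the oscillations. Since $u^\e(-t,-x)$ solves the same equation, we take $t>0$. Let $u_0\in H^1(\R)$ and, given $x\in\R$, set
$$a(y)=y+2tu_0(y)-x .$$
We call $x$ \emph{regular} if, at each zero $y$ of $a$, the derivative $a'(y)$ exists, is not $0$, and satisfies
\begin{equation}\label{Leb}
\int_{|s-y|<\delta}|a'(s)-a'(y)|^2\,ds=o(\delta),\qquad\delta\to0 .
\end{equation}
If $u_0$ is $C^1$, this simply means that $x$ is outside the set $K_t(u_0)$ of critical values of $y+2tu_0(y)$. For regular $x$, the function $a$ has an odd number of zeros $y_0<\dots<y_{2\ell}$, and $a'(y_k)$ has the sign $(-1)^k$. Since $\Sigma(t,x)$ is the image of $\{a>0\}$ by $y\mapsto(x-y)/2t$, formulae \eqref{ZDE} become
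\begin{equation}\label{alt}
ZD[u_0](t,x)=\sum_{k=0}^{2\ell}(-1)^ku_0(y_k),\qquad E[u_0](t,x)=\sum_{k=0}^{2\ell}(-1)^ku_0(y_k)^2 .
\end{equation}
Let $Q(y)=\prod_k(y-y_k)$. The function $q=a/Q$ is continuous and positive. Following \cite{BGGM}, we introduce
\begin{align}
\Phi_k&=\lim_{\delta\to0}\frac1{2\pi}\int_\delta^\infty\log\frac{q(y_k-s)}{q(y_k+s)}\,\frac{ds}s,&&0\le k\le2\ell,\label{Phi}\\
\theta_j&=\frac1{2t\e}\int_{y_{2j}}^{y_{2j+1}}a(y)\,dy+\frac\pi2+\Phi_{2j+1}-\Phi_{2j},&&0\le j<\ell .\label{theta}
\end{align}
Put $\omega_j=e^{-i\theta_j}$. By Lemma \ref{profile} below, exactly one monic polynomial $P(y)=y^{\ell+1}+p_1y^\ell+\cdots$ satisfies
\begin{equation}\label{system}
P(y_{2\ell})=0,\qquad\frac{P(y_{2j})}{|Q'(y_{2j})|^{1/2}}=\omega_j\,\frac{P(y_{2j+1})}{|Q'(y_{2j+1})|^{1/2}}\quad(0\le j<\ell).
\end{equation}
We define
\begin{equation}\label{U}
U^\e(t,x)=\frac1{2t}\Big(x+\sum_{k=0}^{2\ell}y_k+2\re p_1\Big).
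\end{equation}

\begin{theorem}\label{strong}
Let $u_0\in H^1(\R)$ and $t>0$. Almost every $x$ is regular and such that the limits \eqref{Phi} exist. As $\e\to0$,
$$u^\e(t)-U^\e(t)\longrightarrow0\quad\text{almost everywhere and strongly in }L^2(\R).$$
If moreover $u_0'$ is locally H\"older continuous, the convergence is uniform on compact subsets of $\R\setminus K_t(u_0)$. This remains true if $u_0'$ is only continuous, provided one takes $\delta=\sqrt{2t\e}$ in \eqref{Phi} instead of the limit.
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}
\item Theorem \ref{weak} contains Theorems 1 and 2 of \cite{G}; see Remark \ref{cont}. For soliton ensembles attached to positive bell shaped data, weak limits of conserved densities were expressed as alternating sums by Miller and Xu \cite{MX12}. Strong convergence before breaking was known for smooth data, see \cite{MX11,Mae}. Its failure was shown in \cite{G} for rational data with three characteristics.
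\item If $\ell=0$, then $U^\e=u_0(y_0)$. If $\ell=1$, solving \eqref{system} gives
\begin{equation}\label{onephase}
U^\e=u_0(y_2)+\frac{\big(u_0(y_0)-u_0(y_1)\big)(1-r^2)}{1+r^2-2r\cos\theta_0},\qquad r=\sqrt{\frac{y_2-y_1}{y_2-y_0}} .
\end{equation}
In general, $U^\e$ is the leading part of the profile of \cite{BGGM}, written differently; see Remark \ref{DK}. Thus the profile and its phases are due to \cite{DK91,BGGM}, and what is new is the range of validity.
\item The number $\ell$ of phases may be an unbounded function of $x$, and no nonresonance condition is needed. On the other hand, unlike \cite{BGGM}, we obtain no rate of convergence.
\end{enumerate}

The weak limit obeys a maximum principle \cite{G}. The solution itself obeys the following substitute, whatever the number of phases.

\begin{corollary}\label{amplitude}
Let $u_0\in H^1(\R)$ and $t>0$. At every regular point $x$,
$$u_0(y_{2\ell})\le\liminf_{\e\to0}u^\e(t,x)\le\limsup_{\e\to0}u^\e(t,x)\le u_0(y_{2\ell})+4\big(u_0(y_0)-u_0(y_{2\ell})\big).$$
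The constant $4$ cannot be lowered.
\end{corollary}

\subsection{Structure of the paper}
In section \ref{secweak}, we rewrite the explicit formula as a differential equation linking a holomorphic function to an antiholomorphic one. A positivity property selects a unique solution of the limit equation, and this yields Theorem \ref{weak} and Corollary \ref{criterion}. Section \ref{secprofile} contains the algebraic study of \eqref{system}. In section \ref{secpoint}, we analyze the same differential equation at a regular real point, by an approximate factorization of $a$ and stationary phase. Section \ref{secend} completes the proof of Theorem \ref{strong} and gives the bounds of Corollary \ref{amplitude}. Their optimality is checked on an example in section \ref{secex}.

\section{Proof of Theorem \ref{weak} and of the criterion for strong convergence}\label{secweak}

The case $t=0$ is trivial and negative times follow by symmetry. For the rest of the paper we fix $t>0$ and set
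$$h=2t\e,\qquad v=2t\,u^\e(0),\qquad w=2t\,u^\e(t).$$
We write $\|\cdot\|$ for the $L^2$ norm, so that $\|w\|=\|v\|$. Let $L^2_\pm$ be the space of $L^2$ functions with Fourier transform supported in $\pm[0,\infty)$, and let $\Pi$, $\Pi_-$ be the orthogonal projectors onto $L^2_+$, $L^2_-$. Elements of $L^2_\pm$ are identified with their holomorphic extensions to the half planes $\C_\pm$.

\subsection{The resolvent equation}
Assume that $v\in H^1$. On the space of $f\in L^2_+$ such that $e^{ih\xi^2/2}\hat f\in H^1(0,\infty)$, consider the operator
$$Af=A_0f+\Pi(vf),\qquad\widehat{A_0f}(\xi)=i\hat f'(\xi)-h\xi\hat f(\xi)\quad(\xi>0).$$
We use G\'erard's formula \cite{G23} in the form given in \cite[Section 2]{G}. For $z\in\C_+$, the operator $A-z$ has an inverse on $L^2_+$ of norm at most $1/\im z$, and
\begin{equation}\label{explicit}
\Pi w(z)=\frac1{2i\pi}\hat f(0^+),\qquad f=(A-z)^{-1}\Pi v .
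\end{equation}
As in \cite{GH}, we work with the equation satisfied by $f$ rather than with a limit operator.

\begin{lemma}\label{resolvent}
Let $v\in H^1$, $\im z\ge0$, $a(y)=y+v(y)-z$ and $c=\Pi w(z)$. There is $f\in L^2_+\cap H^1_{\rm loc}$, tending to $0$ at infinity, such that $F=1-f$ satisfies
\begin{equation}\label{ODE}
ihF'+aF=g,\qquad g=y-z+c+\Pi_-(vF).
\end{equation}
If $\im z>0$, one can take the function $f$ of \eqref{explicit}. In that case $yf+c\in L^2_+$, and
\begin{equation}\label{square}
\int_\R\frac{w(x)^2}{x-z}\,dx=2\int_\R vf\,dy+2i\pi c^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\im z>0$ and let $f$ be given by \eqref{explicit}. The jump of $\hat f$ at $0$ gives $A_0f=yf+ihf'+c$. Hence
\begin{equation}\label{ODEf}
ihf'+af=\Pi v+\Pi_-(vf)-c,
\end{equation}
which is equivalent to \eqref{ODE}. Any $L^2$ solution of \eqref{ODEf}, with $z$ real or not, lies in $H^1_{\rm loc}$. Multiplying by $\bar f$ and taking imaginary parts, we get $(|f|^2)'\in L^1+L^2$. Thus $|f|^2$ is uniformly continuous and integrable, so it tends to $0$ at infinity.

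Let $f_s=f(\cdot+s)$ and $v_s=v(\cdot+s)$. Then $f_s$ is in the domain of $A$, and
$$(A-z)(f_s-f)=\Pi(v_s-v)-sf_s+\Pi\big((v-v_s)f_s\big).$$
Since $f$ is bounded, the right hand side is $O(|s|)$ in $L^2$. Therefore $f\in H^1$, and $yf+c=A_0f-ihf'\in L^2_+$.

Next, let $\Psi(z)=\int vf\,dy=\langle f,(A-z)f\rangle$. As $\im\langle Af,f\rangle=-|\hat f(0^+)|^2/4\pi$, we have
\begin{equation}\label{ImPsi}
\im\Psi(z)=\pi|\Pi w(z)|^2+\|f\|^2\im z,\qquad|\Psi(z)|\le\frac{\|\Pi v\|^2}{\im z}.
\end{equation}
By the Herglotz representation theorem, $\Psi(z)=\int(x-z)^{-1}d\nu(x)$ for a positive measure $\nu$ of mass at most $\|\Pi v\|^2$. Stieltjes inversion and \eqref{ImPsi} give $\nu\ge|\Pi w|^2dx$. Since $\|\Pi w\|=\|\Pi v\|$, equality holds. Writing $w^2=2|\Pi w|^2+(\Pi w)^2+(\overline{\Pi w})^2$ and using Cauchy's formula, we obtain \eqref{square}.

Finally, let $z=x+i\delta$ with $x\in\R$ and $\delta>0$. By \eqref{ImPsi} and the formula for $\nu$, the number $\delta\|f\|^2/\pi$ is the variance of $\Pi w$ for the Poisson measure of $z$. Since $w\in H^1$, Hardy's inequality gives
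$$\|f\|^2\le\int_\R\frac{|\Pi w(s)-\Pi w(x)|^2}{(s-x)^2}\,ds\le4\|w'\|^2 .$$
Any weak limit point of $f$ as $\delta\to0$ solves \eqref{ODEf} with $z=x$.
\end{proof}

\subsection{A selection principle}
Fix $z\in\C_+$. Given a real $v\in L^2$ and a pair $(f,c)\in L^2_+\times\C$, we set $a=y+v-z$, $F=1-f$ and, for $\zeta\in\C_+$,
$$g^*(\zeta)=\zeta-\bar z+\bar c+\frac1{2i\pi}\int_\R\frac{v(y)\overline{F(y)}}{y-\zeta}\,dy,\qquad N(\zeta)=F(\zeta)g^*(\zeta).$$
We say that $(f,c)$ is \emph{admissible} for $v$ if
\begin{enumerate}
\item[(i)] the nontangential limit of $g^*$ equals $\overline{aF}$ almost everywhere on $\R$;
\item[(ii)] $\im N>0$ on $\C_+$.
\end{enumerate}
Condition (i) is equation \eqref{ODE} with $h=0$. Condition (ii) is the extra information which replaces essential selfadjointness.

\begin{lemma}\label{unique}
For every real $v\in L^2$, there is at most one admissible pair.
\end{lemma}

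\begin{proof}
Let $(f,c)$ be admissible. As $\eta\to+\infty$,
\begin{equation}\label{infinity}
F(i\eta)\to1,\qquad g^*(i\eta)=i\eta-\bar z+\bar c+o(1).
\end{equation}
In particular $F\not\equiv0$, so $F\ne0$ almost everywhere on $\R$. By (i), the boundary value of $N$ is $\bar a|F|^2$. By (ii), $\arg N$ is a bounded harmonic function, so it is the Poisson integral of $\arg\bar a\in(0,\pi)$. This determines $N$ up to a positive factor, which is fixed by \eqref{infinity}. Two admissible pairs therefore have the same $N$, and $|F_1|=|F_2|$ almost everywhere on $\R$.

We now use classical properties of the Smirnov class \cite[Chapters 2 and 3]{Du}. It is an algebra which contains $L^2_+$ and the holomorphic functions with positive imaginary part, hence also the Cauchy integrals of $L^1$ functions. Moreover, its elements are bounded by the essential supremum of the modulus of their boundary values. This class contains $F_1$, $g_2^*$ and $-1/N$, so it contains $F_1/F_2=F_1g_2^*/N$. Thus $|F_1/F_2|\le1$ on $\C_+$. By symmetry, $F_1/F_2$ has modulus $1$, hence is constant. Now \eqref{infinity} gives $F_1=F_2$, then $g_1^*=g_2^*$ and $c_1=c_2$.
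\end{proof}

\begin{lemma}\label{limit}
Let $h_n\to0$, and let $v_n\in H^1$ tend to $v$ in $L^2$. Let $(f_n,c_n)$ be given by \eqref{explicit}, with $c_n=\Pi w_n(z)$. Then $v$ has an admissible pair $(f,c)$, and $f_n\rightharpoonup f$ in $L^2$, $c_n\to c$.
\end{lemma}

\begin{proof}
The sequences $\|f_n\|$ and $c_n$ are bounded. By Lemma \ref{unique}, it suffices to show that the weak limit $(f,c)$ of a subsequence is admissible. Since $v_nf_n\rightharpoonup vf$ in $L^1$, the functions $g_n^*$ and $N_n$ converge pointwise on $\C_+$ to $g^*$ and $N$.

Let $\mathcal P_\zeta$ be the Poisson kernel. The boundary value of $g_n^*$ is $\bar g_n$, so \eqref{ODE} gives
$$\overline{g_n^*(\zeta)}-(\bar\zeta-z+c_n)=\int_\R\mathcal P_\zeta\,\big(-ih_nf_n'+v_nF_n-(y-z)f_n-c_n\big)\,dy .$$
As $\mathcal P_\zeta'$ and $y\mathcal P_\zeta$ are in $L^2$, the right hand side tends to the Poisson integral of $aF-(y-z+c)$. Fatou's theorem then yields (i).

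By Lemma \ref{resolvent}, $f_n$ is bounded and $yf_n+c_n\in L^2_+$. Hence $N_n-\zeta$ belongs to $\C+L^2_+$ and is the Poisson integral of its boundary values. On the real line, \eqref{ODE} gives
$$\im(F_n\bar g_n)=|F_n|^2\im z-\frac{h_n}2\big(|F_n|^2\big)' .$$
Consequently
$$\im N_n(\zeta)\ge\im\zeta+\frac{h_n}2\int_\R\mathcal P_\zeta'\,|F_n|^2\,dy .$$
The last integral is bounded in $n$. Thus $\im N(\zeta)\ge\im\zeta$, which proves (ii).
\end{proof}

\subsection{Identification of the limit}
We claim that the admissible pair of any real $v\in L^2$ satisfies
\begin{equation}\label{ident}
2i\pi c=\int_\R\int_0^{v(y)}\frac{d\lambda\,dy}{y+\lambda-z},\qquad\int_\R vf\,dy+i\pi c^2=\int_\R\int_0^{v(y)}\frac{\lambda\,d\lambda\,dy}{y+\lambda-z}.
\end{equation}
The left hand sides are continuous functions of $v\in L^2$, by Lemma \ref{limit} and a diagonal argument. So are the right hand sides, because
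$$\frac1{|y+\lambda-z|}\le\min\Big(\frac1{\im z},\ \frac1{|y-z|}+\frac{|\lambda|}{(\im z)^2}\Big).$$
We may therefore assume that $v\in C_c^\infty$. In this case the first identity is known \cite{Ch}, and the following computation gives both.

Let $\beta(y)=\int_0^{v(y)}(y+\lambda-z)^{-1}d\lambda$, so that $\beta\in C_c^\infty$ and $a=(y-z)e^\beta$. With $g$ as in \eqref{ODE}, condition (i) reads
$$e^{\Pi\beta}F=e^{-\Pi_-\beta}\frac g{y-z}.$$
The left hand side is in $1+L^2_+$ and the right hand side is in $1+L^2_-$, so both equal $1$. Hence, for $\zeta\in\C_-$,
$$\zeta-z+c+\frac1{2i\pi}\int_\R\frac{vF}{\zeta-y}\,dy=(\zeta-z)\exp\Big(\frac1{2i\pi}\int_\R\frac\beta{\zeta-y}\,dy\Big).$$
Expanding in powers of $1/(\zeta-z)$, we find $2i\pi c=\int\beta$ and $\int vF=\int(y-z)\beta+i\pi c^2$. Since $(y-z)\beta=v-\int_0^v\lambda(y+\lambda-z)^{-1}d\lambda$, this proves \eqref{ident}.

\begin{proof}[Proof of Theorem \ref{weak}]
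Write $u=ZD[u_0](t,x)$ and $\Sigma=\Sigma(t,x)$. The function $\one_\Sigma-\one_{(-\infty,u)}$ has integral $0$, so
\begin{equation}\label{defect}
E[u_0]-u^2=\int_\R2(\lambda-u)\big(\one_\Sigma-\one_{(-\infty,u)}\big)\,d\lambda=2\int_{\Sigma\triangle(-\infty,u)}|\lambda-u|\,d\lambda .
\end{equation}
In particular $\|ZD[u_0](t)\|\le\|u_0\|$.

Let $\e_n\to0$. Since the flow is continuous on $L^2$ for each $\e_n$, we may assume that $u^{\e_n}(0)\in H^1$, at the cost of changing $u^{\e_n}(0)$ and $u^{\e_n}(t)$ by $o(1)$ in $L^2$. Apply Lemma \ref{limit}, \eqref{square} and \eqref{ident} with $v=2tu_0$. After the change of variable $x=y+\lambda$, we get, for all $z\in\C_+$,
$$\int_\R\frac{u^{\e_n}(t,x)}{x-z}\,dx\to\int_\R\frac{ZD[u_0](t,x)}{x-z}\,dx,\qquad\int_\R\frac{u^{\e_n}(t,x)^2}{x-z}\,dx\to\int_\R\frac{E[u_0](t,x)}{x-z}\,dx .$$
The functions $(x-z)^{-1}$ and their conjugates span a dense subspace of $L^2(\R)$ and of $C_0(\R)$. This proves the theorem for $\varphi\in C_0(\R)$. It extends to bounded continuous $\varphi$ because the total masses converge as well.
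\end{proof}

\begin{proof}[Proof of Corollary \ref{criterion}]
The measure $E[u_0]\,dx$ has no atoms, so Theorem \ref{weak} also holds with $\varphi=\one_I$. The formula then follows from \eqref{defect}.

Let $\Gamma(y)=y+2tu_0(y)$. By this formula, the convergence is strong if and only if, for almost every $x$, the set $\{\Gamma>x\}$ is a right half line up to a null set. This holds if $\Gamma$ is almost everywhere equal to a nondecreasing function. Conversely, if it holds for a countable dense set of values of $x$, then $\Gamma$ is nondecreasing outside the union of the corresponding null sets.
\end{proof}

\begin{remark}\label{cont}
The continuity of \eqref{ident} in $v$ shows that $u_0\mapsto ZD[u_0](t)$ is continuous from $L^2$ to weak $L^2$. Since $\partial_tu^\e$ is bounded in $H^{-2}$, the weak convergence of $u^\e(t)$ is locally uniform in $t$, and the limit is weakly continuous in $t$. Thus all the assertions of \cite[Theorem 1]{G} hold without $L^\infty$ bounds. The derivation of \eqref{alt} applies unchanged to the data of \cite[Theorem 2]{G}.
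\end{remark}

\section{The multiphase profile}\label{secprofile}

In this section $x$ and $y_0<\dots<y_{2\ell}$ are arbitrary real numbers. We denote by $\overline{\mathbb D}$ the closed unit disc and by $\T$ its boundary.

\begin{lemma}\label{profile}
For $\omega\in\overline{\mathbb D}^\ell$, the only polynomial of degree at most $\ell$ satisfying \eqref{system} is $0$. Hence \eqref{system} has a unique monic solution $P_\omega=y^{\ell+1}+p_1(\omega)y^\ell+\cdots$. For $\omega\in\T^\ell$, the number $W(\omega)=x+\sum_ky_k+2\re p_1(\omega)$ satisfies
\begin{gather}
x-y_{2\ell}\le W(\omega)\le x-y_{2\ell}+4(y_{2\ell}-y_0),\label{Wbound}\\
W(\omega)^2=\sum_{k=0}^{2\ell}(-1)^k(x-y_k)^2+\re\sum_{\nu\in\N^\ell\setminus\{0\}}\gamma_\nu\,\omega^\nu .\label{Wsquare}
\end{gather}
Here $\N=\{0,1,\dots\}$, the $\gamma_\nu$ are continuous functions of $(x,y_0,\dots,y_{2\ell})$, and $\sum|\gamma_\nu|<\infty$.
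\end{lemma}

\begin{proof}
The case $\ell=0$ is immediate, so let $\ell\ge1$. For a solution $P$ of \eqref{system}, put
$$\mathcal R(y)=\frac{P(y)\overline{P(\bar y)}}{Q(y)},\qquad n_k=\frac{|P(y_k)|^2}{|Q'(y_k)|}.$$
Then $\mathcal R(y_{2\ell})=0$, the residue of $\mathcal R$ at $y_k$ is $(-1)^kn_k$, and $n_{2j}\le n_{2j+1}$. If $\deg P\le\ell$, then $\mathcal R(y)/(y-y_{2\ell})=O(y^{-2})$, so the sum of the residues of this function vanishes:
$$\sum_{j<\ell}\Big(\frac{n_{2j+1}}{y_{2\ell}-y_{2j+1}}-\frac{n_{2j}}{y_{2\ell}-y_{2j}}\Big)=0 .$$
Since $0<y_{2\ell}-y_{2j+1}<y_{2\ell}-y_{2j}$, all the $n_k$ vanish, and $P=0$. By Cramer's rule, $P_\omega$ exists and is holomorphic in $\omega$ near $\overline{\mathbb D}^\ell$. Note that $P_0=\prod_{j=0}^\ell(y-y_{2j})$.

Now let $\omega\in\T^\ell$ and $P=P_\omega$, so that $n_{2j}=n_{2j+1}$. Set $n=\sum_{j<\ell}n_{2j}\one_{[y_{2j},y_{2j+1}]}$. The partial fraction expansion of $\mathcal R$ reads
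\begin{equation}\label{fractions}
\mathcal R(y)=y-x+W-\int_\R\frac{n(s)}{(y-s)^2}\,ds,\qquad y\notin[y_0,y_{2\ell-1}].
\end{equation}
Taking $y=y_{2\ell}$, we obtain
$$V:=W-x+y_{2\ell}=\int_\R\frac{n(s)}{(y_{2\ell}-s)^2}\,ds\ge0 .$$
Next take $y=y_{2\ell}-3(y_{2\ell}-y_0)$. Then $\mathcal R(y)\le0$, and $|y-s|\ge2|y_{2\ell}-s|$ on the support of $n$. Hence $V-3(y_{2\ell}-y_0)\le V/4$, which proves \eqref{Wbound}.

By \eqref{fractions}, $\mathcal R(x+Y)/Y=1+W/Y+O(Y^{-3})$ as $Y\to\infty$. Take logarithms and compare the coefficients of $Y^{-2}$. If $z_0,\dots,z_\ell$ are the roots of $P_\omega$, this gives
$$W^2=2\re\sum_{j=0}^\ell(x-z_j)^2-\sum_{k=0}^{2\ell}(x-y_k)^2 .$$
The first sum is a polynomial in the coefficients of $P_\omega$, hence is holomorphic near $\overline{\mathbb D}^\ell$. Its value at $\omega=0$ is $\sum_j(x-y_{2j})^2$, and its Taylor expansion yields \eqref{Wsquare}.
\end{proof}

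\begin{remark}\label{DK}
Let us compare \eqref{U} with \cite{DK91,BGGM}; this is not used in the proofs. Writing $P_\omega=P_0\cdot\big(1+\sum_{k<\ell}\alpha_k/(y-y_{2k})\big)$ turns \eqref{system} into $\sum_k{\bf M}_{jk}\alpha_k=1$, where
$${\bf M}_{jk}=\kappa_je^{i\theta_j}\delta_{jk}+\frac1{y_{2k}-y_{2j+1}},\qquad\kappa_j=\frac{P_0'(y_{2j})\,|Q'(y_{2j+1})|^{1/2}}{P_0(y_{2j+1})\,|Q'(y_{2j})|^{1/2}}>0 .$$
Moreover $W=\sum_k(-1)^k(x-y_k)+2\re\sum_k\alpha_k$. Evaluating the sum $\sum_{j,k}(y_{2k}-y_{2j+1}){\bf M}_{jk}({\bf M}^{-1})_{kj}$ in two ways, we get
$$U^\e=u_0(y_{2\ell})+\sum_{j<\ell}\big(u_0(y_{2j+1})-u_0(y_{2j})\big)-2\e\im\partial_x\log\det{\bf M},$$
where $\partial_x$ acts only on the fast phases, by the rule $h\,\partial_x\theta_j=y_{2j}-y_{2j+1}$. Up to the order of the indices, $2t{\bf M}$ is the matrix used in \cite{BGGM}.
\end{remark}

\section{The asymptotics at a regular point}\label{secpoint}

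From now on $v=2tu_0\in H^1$. Let $\Phi_k^h$ be the expression \eqref{Phi} with $\delta=\sqrt h$ instead of the limit. Let $\omega^h\in\T^\ell$ be defined by \eqref{theta} and $\omega^h_j=e^{-i\theta_j}$, with $\Phi^h_k$ in place of $\Phi_k$.

\begin{proposition}\label{point}
Let $\mathcal K$ be a single regular point or, if $v$ is $C^1$, a compact interval of regular points. Then $w(x)-W(\omega^h)\to0$ as $h\to0$, uniformly for $x\in\mathcal K$.
\end{proposition}

We need a simple form of Calder\'on's commutator estimate \cite{Ca65}, whose classical proof we recall.

\begin{lemma}\label{hankel}
If $b\in H^1$ and $f\in L^2_+\cap L^\infty$, then the distribution $bf'\in H^{-1}$ satisfies $\|\Pi_-(bf')\|\le2\|b'\|\,\|f\|_{L^\infty}$.
\end{lemma}

\begin{proof}
Let $\hat\varphi\in C_c^\infty(0,\infty)$. The spectrum of $f\varphi'$ is bounded away from $0$, so $f\varphi'$ has a primitive $G\in L^2_+\cap H^1$. By Plancherel's theorem,
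$$\|G\|^2=4\iint_{\C_+}|G'(y+i\eta)|^2\,\eta\,dy\,d\eta,$$
and the same holds for $\varphi$. Hence $\|G\|\le\|f\|_{L^\infty}\|\varphi\|$. The action of $bf'$ on $\varphi$ is $-\int f(b\varphi)'=\int b'(G-f\varphi)$, and the lemma follows by duality.
\end{proof}

The rest of the section is the proof of Proposition \ref{point}. All constants and all $o(\cdot)$ are uniform for $x\in\mathcal K$. On $\mathcal K$, the integer $\ell$ is constant, and the $y_k$ are bounded and uniformly separated. Let $d(y)=\min_k|y-y_k|$. Property \eqref{Leb} holds uniformly at the $y_k$. It implies that $a(y)/(y-y_k)\to a'(y_k)$ as $y\to y_k$, and that
\begin{equation}\label{basic}
C^{-1}d\le|a|\le Cd,\qquad\int_{d<\delta}|a'|^2\,dy\le C\delta\quad\text{for all }\delta>0 .
\end{equation}
By the Cauchy--Schwarz inequality and a dyadic decomposition,
\begin{equation}\label{dyadic}
\int_\R\frac{|a'|\,dy}{\max(d,\delta)^p}\le C_p\,\delta^{1-p},\qquad p>1,\ \delta>0 .
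\end{equation}

\subsection{An approximate factorization}
Let $\mu=\log\big((1+y^2)^\ell q\big)$. This function is continuous, and $|\mu|\le C\langle y\rangle^{-1}$, where $\langle y\rangle=(1+y^2)^{1/2}$. Away from the zeros of $a$, we have $|\mu'|\le C(|v'|\langle y\rangle^{-1}+\langle y\rangle^{-2})$. Near $y_k$,
$$\mu'=\frac{a'-a/(y-y_k)}a+O(1),$$
so $\int_{\delta<d<2\delta}|\mu'|^2=o(1/\delta)$ by \eqref{Leb}. Summing over dyadic scales, we get $\int_{d>\delta}\langle y\rangle^2|\mu'|^2=o(1/\delta)$ as $\delta\to0$.

Let $\mu_h$ be the continuous function which equals $\mu$ on $\{d\ge\sqrt h\}$ and is affine on each remaining interval. Then
$$\|\mu_h-\mu\|_{L^\infty}=o(1),\qquad\|\mu_h\|\le C,\qquad\|\langle y\rangle\mu_h'\|=o(h^{-1/4}).$$
Set $M=\exp(\Pi_-\mu_h)$. Then $|M|^2=e^{\mu_h}$ and $M^{\pm1}-1\in L^2_-\cap H^1$. Since $\int\mu_h'=0$, we have $y\,\Pi_-\mu_h'=\Pi_-(y\mu_h')$. Therefore
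\begin{equation}\label{M}
C^{-1}\le|M|\le C,\qquad\|M-1\|\le C,\qquad\|\langle y\rangle M'\|=o(h^{-1/4}).
\end{equation}
Moreover
\begin{equation}\label{factor}
a=\frac{Q\,M\overline M}{(1+y^2)^\ell}+a_h,\qquad\|a_h\|=o(h^{3/4}),
\end{equation}
because $a_h=a(1-e^{\mu_h-\mu})$ is $o(\sqrt h)$ and is supported in $\{d\le\sqrt h\}$.

The argument of $M$ is given by the Hilbert transform,
$$\im\Pi_-\mu_h(y)=-\frac1{2\pi}\int_0^\infty\big(\mu_h(y-s)-\mu_h(y+s)\big)\frac{ds}s .$$
At $y=y_k$, the range $s<\sqrt h$ contributes $o(1)$. In the range $s>\sqrt h$, replacing $\mu_h$ by $\mu$ costs $o(1)$. We also have
$$\frac1{2\pi}\int_0^\infty\log\frac{1+(y-s)^2}{1+(y+s)^2}\,\frac{ds}s=-\arctan y,\qquad y-i=-i\langle y\rangle e^{i\arctan y}.$$
Since $q(y_k)=a'(y_k)/Q'(y_k)$, we conclude that
\begin{equation}\label{Myk}
\frac{M(y_k)}{(y_k-i)^\ell}=i^\ell\,\Big|\frac{a'(y_k)}{Q'(y_k)}\Big|^{1/2}e^{-i\Phi_k^h}+o(1).
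\end{equation}

\subsection{Reduction to a polynomial}
Let $f,F,g,c$ be given by Lemma \ref{resolvent} with $z=x$.

\begin{lemma}\label{reduction}
There are a monic polynomial $P=y^{\ell+1}+p_1y^\ell+\cdots$ and a function $\rho\in L^2_-$ such that
\begin{equation}\label{rep}
g=\frac{MP}{(y-i)^\ell}+\rho,\qquad\|\rho\|=o(h^{3/4})\big(1+\|f\|_{L^\infty}\big).
\end{equation}
Furthermore, $w(x)=x+\sum_ky_k+2\re p_1$.
\end{lemma}

\begin{proof}
Let $\Xi=-ih(M^{-1}-1)f'+a_hF/M\in H^{-1}$. By Lemma \ref{hankel}, \eqref{M} and \eqref{factor}, the function $\rho=M\,\Pi_-\Xi$ lies in $L^2_-$ and satisfies the estimate in \eqref{rep}. Multiplying \eqref{ODE} by $(y-i)^\ell/M$ and using \eqref{factor}, we get
$$(y-i)^\ell\Big(\frac gM-\Pi_-\Xi\Big)=(y-i)^\ell\big(\Pi\Xi-ihf'\big)+\frac{Q\,\overline MF}{(y+i)^\ell}.$$
The Fourier transform of the left hand side is supported in $(-\infty,0]$, and that of the right hand side in $[0,\infty)$. So both sides equal a polynomial $P$. As $P/(y-i)^{\ell+1}\in1+L^2$, this polynomial is monic of degree $\ell+1$.

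For large $y>0$, we have $|g-\rho|^2=a|P|^2/Q$, where
$$a=y-x+v,\qquad\frac{|P|^2}Q=y+\sum_ky_k+2\re p_1+O(1/y).$$
Thus $|g-\rho|=y+\frac12\big(\sum_ky_k+2\re p_1-x\big)$, modulo a function which is square integrable near $+\infty$. By the definition of $g$, we also have $|g-\rho|=y-x+\re c$, modulo such a function. The two constants must agree, and $w(x)=2\re c$.
\end{proof}

It remains to show that $P-P_{\omega^h}\to0$. Let $|P|\ge1$ be the largest modulus of the coefficients of $P$, and set
$$\Lambda=|P|+\sqrt h\,\|f\|_{L^\infty},\qquad\psi=\frac{MP}{(y-i)^\ell}-a .$$
The number $\Lambda$ is finite, but it is not yet known to be bounded as $h\to0$. We have
$$\psi'=\frac{M'P}{(y-i)^\ell}+M\Big[\Big(\frac P{(y-i)^\ell}\Big)'-1\Big]+(M-1)-v',$$
and the bracket is $O(|P|\langle y\rangle^{-2})$. Hence \eqref{M} and \eqref{rep} give
\begin{equation}\label{small}
\begin{gathered}
\|\rho\|=o(h^{1/4})\Lambda,\qquad\|\psi'\|=o(h^{-1/4})\Lambda,\\
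|\psi(y_k)|\le C|P|,\qquad|\psi|\le C\Lambda\big(1+h^{-1/4}d^{1/2}\big).
\end{gathered}
\end{equation}
Let $S$ be a real primitive of $a$, and introduce the amplitude $B=\sqrt h\,e^{-iS/h}f$. Equation \eqref{ODE} reads $ihf'+af=-\psi-\rho$, that is,
\begin{equation}\label{B}
B'=\frac i{\sqrt h}\,e^{-iS/h}(\psi+\rho).
\end{equation}

\subsection{Study of the amplitude}
We show that, up to $o(\Lambda)$, the function $B$ has an explicit jump at each $y_k$, is constant on each interval where $a>0$, and vanishes where $a<0$.

\smallskip\noindent\emph{Step 1: near a zero of $a$.}
Fix $R\ge1$. For $|s|\le R$, we have
$$S(y_k+\sqrt h\,s)=S(y_k)+\tfrac12ha'(y_k)s^2+o(h),\qquad\psi(y_k+\sqrt h\,s)=\psi(y_k)+o(\Lambda).$$
Also $\int_{-R}^R|\rho(y_k+\sqrt h\,s)|\,ds=o(\Lambda)$ by \eqref{small}. So, uniformly for $|s|\le R$,
\begin{multline}\label{cross}
B(y_k+\sqrt h\,s)-B(y_k-\sqrt h\,R)\\
=i\psi(y_k)e^{-iS(y_k)/h}\int_{-R}^se^{-ia'(y_k)\sigma^2/2}\,d\sigma+o(\Lambda).
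\end{multline}
From now on we let $R=R(h)$ tend to infinity so slowly that \eqref{cross} still holds and $R\sqrt h\to0$. The right hand side of \eqref{cross} is bounded by $C|P|+o(\Lambda)$. By Fresnel's formula and \eqref{Myk}, the jump $\Delta_k=B(y_k+R\sqrt h)-B(y_k-R\sqrt h)$ satisfies
\begin{equation}\label{jump}
\Delta_k=i^{\ell+1}\sqrt{2\pi}\,\frac{P(y_k)}{|Q'(y_k)|^{1/2}}\exp\Big[-i\Big(\frac{S(y_k)}h+(-1)^k\frac\pi4+\Phi_k^h\Big)\Big]+o(\Lambda).
\end{equation}

\smallskip\noindent\emph{Step 2: the region $a>0$.}
We claim that, uniformly over the bounded intervals $J\subset\{a>0,\ d\ge R\sqrt h\}$,
\begin{equation}\label{transport}
\int_JB'\,dy=o(\Lambda).
\end{equation}
An integration by parts, together with \eqref{basic}, \eqref{dyadic} and \eqref{small}, gives
$$\Big|\int_Je^{-iS/h}\psi\,dy\Big|\le2h\sup_J\frac{|\psi|}a+h\int_J\Big(\frac{|\psi'|}a+\frac{|\psi|\,|a'|}{a^2}\Big)dy\le C\Lambda\sqrt h\,R^{-1/2}.$$
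For the term involving $\rho$, we use the sign of its frequencies. If $\xi\ge0$, then $a+h\xi\ge C^{-1}\max(d,\sqrt h+h\xi)$ on $J$. So, by \eqref{dyadic},
$$\Big|\int_Je^{-iS/h-i\xi y}\,dy\Big|\le\sup_J\frac{2h}{a+h\xi}+h\int_J\frac{|a'|\,dy}{(a+h\xi)^2}\le\frac C{h^{-1/2}+\xi}.$$
The norm of the right hand side in $L^2(0,\infty)$ is $Ch^{1/4}$. Since $\rho\in L^2_-$, Plancherel's theorem yields
$$\Big|\int_Je^{-iS/h}\rho\,dy\Big|\le Ch^{1/4}\|\rho\|=o(\sqrt h)\Lambda .$$
In view of \eqref{B}, this proves \eqref{transport}.

\smallskip\noindent\emph{Step 3: the region $a<0$.}
We claim that
\begin{equation}\label{elliptic}
B=o(\Lambda)\quad\text{uniformly on }\{a<0,\ d\ge R\sqrt h\}.
\end{equation}
Let $y_*$ be in this set. Put $d_*=d(y_*)$, $\tau=h/|a(y_*)|$ and
$$\tilde f(s)=\Lambda^{-1}\sqrt h\,f(y_*+\tau s).$$
Then $\tilde f\in L^2_+$, $|\tilde f|\le1$, and $\tau\le Ch/d_*\le Cd_*/R^2$. Fix $L\ge1$ and let $|s|\le L$. For small $h$, we have $d(y_*+\tau s)<2d_*$. By \eqref{B} and \eqref{small},
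\begin{align*}
|B(y_*+\tau s)-B(y_*)|&\le\frac{C_L\Lambda}{\sqrt h}\Big(\tau\big(1+h^{-1/4}d_*^{1/2}\big)+\tau^{1/2}h^{1/4}\Big)\\
&\le C_L\Lambda R^{-1/2}.
\end{align*}
By \eqref{basic} and the Cauchy--Schwarz inequality,
$$\Big|\frac{S(y_*+\tau s)-S(y_*)}h+s\Big|\le C_L\,\frac{\tau^{3/2}d_*^{1/2}}h\le\frac{C_L}R .$$
Thus $|\tilde f(s)-\tilde f(0)e^{-is}|\le C_LR^{-1/2}$ for $|s|\le L$. On the other hand, since $\tilde f\in L^2_+$,
$$\int_\R\frac{\tilde f(s)}{(s+i)^2}\,ds=0,\qquad\text{whereas}\qquad\int_\R\frac{e^{-is}}{(s+i)^2}\,ds=-\frac{2\pi}e .$$
Therefore $|\tilde f(0)|\le C_LR^{-1/2}+C/L$. Letting $h\to0$ and then $L\to\infty$, we obtain \eqref{elliptic}.

\subsection{End of the proof of Proposition \ref{point}}
The set $\{a>0\}$ is the union of the intervals $(y_{2j},y_{2j+1})$, $j<\ell$, and of $(y_{2\ell},\infty)$. Combining \eqref{elliptic}, \eqref{cross} and \eqref{transport}, we get
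$$\sqrt h\,\|f\|_{L^\infty}=\|B\|_{L^\infty}\le C|P|+o(\Lambda).$$
Hence $\Lambda\le C|P|$ for small $h$.

For $j<\ell$, the amplitude $B$ is $o(\Lambda)$ at $y_{2j}-R\sqrt h$ and at $y_{2j+1}+R\sqrt h$. So \eqref{transport} gives $\Delta_{2j}+\Delta_{2j+1}=o(|P|)$. Since $B$ tends to $0$ at $+\infty$, we get $\Delta_{2\ell}=o(|P|)$ in the same way. By \eqref{jump} and the definition of $\omega^h$, these relations say that
$$P(y_{2\ell})=o(|P|),\qquad\frac{P(y_{2j})}{|Q'(y_{2j})|^{1/2}}-\omega_j^h\,\frac{P(y_{2j+1})}{|Q'(y_{2j+1})|^{1/2}}=o(|P|).$$
The polynomial $P-P_{\omega^h}$ has degree at most $\ell$ and satisfies the same relations. By Lemma \ref{profile} and the compactness of $\mathcal K\times\T^\ell$, this linear system has a uniformly bounded inverse, and $P_{\omega^h}$ is bounded. Thus $|P-P_{\omega^h}|=o(|P|)$. It follows that $P$ is bounded and that $P-P_{\omega^h}\to0$. The last assertion of Lemma \ref{reduction} completes the proof. \qed

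\section{Proof of Theorem \ref{strong} and of the amplitude bounds}\label{secend}

The inequalities of Corollary \ref{amplitude} follow from Proposition \ref{point} and \eqref{Wbound}, since $x-y_k=2tu_0(y_k)$. The proposition also gives the two statements of Theorem \ref{strong} on uniform convergence. Indeed, if $u_0'$ is locally H\"older continuous, then so is $q$, uniformly for $x\in\mathcal K$, and $\Phi_k^h\to\Phi_k$ uniformly. We now treat a general $u_0\in H^1$, and we write $\Gamma(y)=y+v(y)$.

\subsection{Convergence almost everywhere}
Let $Z$ be the set of points $y$ where $\Gamma'(y)$ does not exist, or vanishes, or where \eqref{Leb} fails. By Lebesgue's differentiation theorem, $\Gamma'=0$ almost everywhere on $Z$. As $\Gamma$ is locally absolutely continuous, $|\Gamma(Z)|\le\int_Z|\Gamma'|=0$. So almost every $x$ is regular.

For the limits \eqref{Phi}, we use the existence of principal values on rectifiable sets, see \cite[Chapter 20]{Mat} and \cite{Mas}. \emph{Let $K$ be smooth on $\R^2\setminus\{0\}$, odd and homogeneous of degree $-1$. Let $m$ be a finite Borel measure on $\R^2$, and let $\mathcal C$ be a rectifiable curve. Then
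$$\lim_{\delta\to0}\int_{|p-p'|>\delta}K(p-p')\,dm(p')$$
exists and is finite for almost every $p\in\mathcal C$ with respect to arc length.}

Given an integer $n\ge2$, let $\mathcal C$ be the graph of $\Gamma$ over $[-n,n]$, and let $m$ be the image of $dy$ on this graph. Take $K(s,\sigma)=s^{-1}\varphi(\sigma/s)$, where $\varphi\in C_c^\infty(\R)$ equals $\log|\lambda|$ for $1/n\le|\lambda|\le n$. At a point of differentiability of $\Gamma$, the truncations $|p-p'|>\delta$ and $|y-y'|>\delta/\langle\Gamma'(y)\rangle$ differ by a set of measure $o(\delta)$, on which the kernel is $O(1/\delta)$. Letting $n$ vary, we find a subset of the graph of $\Gamma$, of length $0$, outside which the following holds. If $y\notin Z$ and $s_0>0$ is small, then
$$\int_{\delta<|s|<s_0}\log\Big|\frac{\Gamma(y+s)-\Gamma(y)}s\Big|\,\frac{ds}s$$
has a finite limit as $\delta\to0$. The exceptional set projects onto a null set of values $x=\Gamma(y)$. For $y=y_k$, the above logarithm differs from $\log q(y_k+s)$ by a smooth function of $s$ near $0$. Finally, the integrand in \eqref{Phi} is $O(s^{-2})$ at infinity. Hence the limits \eqref{Phi} exist for almost every $x$.

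At such a regular point, $\Phi_k^h\to\Phi_k$. Put $W_h=2tU^\e(t)$. Since $W$ is uniformly continuous on $\T^\ell$, Proposition \ref{point} shows that $w-W_h\to0$ almost everywhere.

\subsection{Convergence in $L^2$}
By \eqref{Wbound},
\begin{equation}\label{dom}
|W_h(x)|\le7v^*(x),\qquad v^*(x)=\sup_{|y-x|\le\|v\|_{L^\infty}}|v(y)| .
\end{equation}
Since $v\in H^1$, the Sobolev inequality on bounded intervals shows that $v^*\in L^2$. We claim that
\begin{equation}\label{mass}
\|W_h\|^2\longrightarrow\int_\R\sum_k(-1)^k(x-y_k)^2\,dx=\|v\|^2,
\end{equation}
where the equality comes from \eqref{alt}.

Given $\ell$ and nontrivial closed intervals $J_0,\dots,J_{\ell-1}$ with rational endpoints, consider the set of regular $x$ with $2\ell+1$ zeros such that $J_j\subset(y_{2j},y_{2j+1})$ for all $j<\ell$. These measurable sets form a countable cover of the regular points. We refine this cover into a countable partition by bounded measurable sets $X$, on each of which $\sum_\nu|\gamma_\nu|$ is bounded. By \eqref{dom} and \eqref{Wsquare}, it suffices to prove that
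\begin{equation}\label{RL}
\int_X\gamma_\nu\,\omega^\nu\,dx\longrightarrow0,\qquad\nu\in\N^\ell\setminus\{0\}.
\end{equation}
Up to a unimodular factor independent of $h$, we have $\omega^\nu=e^{-i\Theta(x)/h}$, where
$$\Theta=\sum_{j<\ell}\nu_j\vartheta_j,\qquad\vartheta_j(x)=\int_{y_{2j}(x)}^{y_{2j+1}(x)}\big(\Gamma(y)-x\big)\,dy .$$
The interval $(y_{2j},y_{2j+1})$ is the component of $\{\Gamma>x\}$ containing $J_j$, so it shrinks as $x$ increases in $X$. Hence
$$\vartheta_j(x)-\vartheta_j(x')\ge|J_j|\,(x'-x),\qquad x,x'\in X,\ x<x'.$$
All the $\nu_j$ are nonnegative, so no cancellation between the phases can occur: $\Theta$ is injective on $X$, with a Lipschitz inverse. The image by $\Theta$ of an integrable density on $X$ is therefore absolutely continuous. The Riemann--Lebesgue lemma gives \eqref{RL}, and \eqref{mass} follows.

The functions $|w-W_h|$ are bounded in $L^2$ and tend to $0$ almost everywhere, so they tend to $0$ weakly in $L^2$. By \eqref{dom}, $\langle w-W_h,W_h\rangle\to0$. Using $\|w\|=\|v\|$ and \eqref{mass}, we conclude that
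$$\|w-W_h\|^2=\|v\|^2-\|W_h\|^2-2\langle w-W_h,W_h\rangle\longrightarrow0 .$$
This completes the proof of Theorem \ref{strong}. \qed

\section{Two special cases and the optimality of the amplitude bound}\label{secex}

First, let $u_0$ be the characteristic function of $(-1,1)$, whose weak limit is computed in \cite{G}, and let $0<t\le1$. If $1<x<1+2t$, then $\Sigma(t,x)=(-\infty,0)\cup(\sigma,1)$ with $\sigma=(x-1)/2t$. Hence $E[u_0]-ZD[u_0]^2=2\sigma(1-\sigma)$ there. For the other values of $x$, the set $\Sigma(t,x)$ is a half line. By Corollary \ref{criterion}, the convergence is strong outside $[1,1+2t]$, and
$$\lim_{\e\to0}\big\|u^\e(t)-ZD[u_0](t)\big\|_{L^2(\R)}^2=\frac{2t}3 .$$

Second, let $u_0(y)=\max(1-|y|,0)$, which lies in $H^1(\R)$, and let $t>1/2$. Every $x\in(1,2t)$ is regular, with
$$y_0=\frac{x-2t}{2t+1},\qquad y_1=\frac{2t-x}{2t-1},\qquad y_2=x .$$
The limits \eqref{Phi} exist, because $a$ is affine near these points. Proposition \ref{point} and \eqref{onephase} give
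$$u^\e(t,x)=\frac{x+1}{2t+1}\,\frac{(1-r^2)^2}{1+r^2-2r\cos\theta_0}+o(1),$$
where
$$r^2=\frac{(x-1)(2t+1)}{(x+1)(2t-1)},\qquad\theta_0=\frac{(2t-x)^2}{\e(4t^2-1)}+\frac\pi2+\Phi_1-\Phi_0 .$$
Here $u_0(y_0)=(x+1)/(2t+1)$ and $u_0(y_2)=0$. Therefore
$$\limsup_{\e\to0}u^\e(t,x)=(1+r)^2\,u_0(y_0).$$
Since $r\to1$ as $x\to2t$, the constant $4$ in Corollary \ref{amplitude} is optimal.

\end{document}
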